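\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Steady Navier--Stokes flows with large forces]
{$L^p$-solutions of the steady Navier--Stokes equations\\ with forces of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $2\le p<3$ we determine all the forces for which the steady Navier--Stokes equations in $\R^3$ have a weak solution in $L^p$. No smallness is needed: the condition obtained by inserting an $L^p$ field in the equations is already sufficient. No solution is isolated in $L^p$, a statement which is false for $p=3$. As a consequence, the $L^p$ existence criterion of Bjorland, Brandolese, Iftimie and Schonbek holds for arbitrarily large forces when $\frac32<p<3$.

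The proof rests on the construction of a nonzero solution of the unforced equations which is smooth outside one point and belongs to $L^p$ for every $\frac32<p<3$.
\end{abstract}

\maketitle

\section{Introduction}

We study the steady Navier--Stokes system in $\R^3$,
\begin{equation}\label{SNS}
-\Delta U+\dv(U\otimes U)+\nabla P=f,\qquad \dv U=0 .
\end{equation}
By a solution we mean a field $U\in L^2_\loc$ which satisfies \eqref{SNS} in the sense of distributions on all of $\R^3$, for some pressure $P$. We treat two problems.

The first is to decide which forces admit a solution in $L^p$. We answer this completely for $2\le p<3$, and obtain solutions for large forces in the whole range $1\le p<3$.

The second is whether a steady flow can have an isolated singularity when no force acts, not even at the singular point. We show that it can, with a velocity which is $O(|x|^{-1-\delta})$ near the singularity for every $\delta>0$. This flow is our tool for the first problem.

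\medskip
Bjorland, Brandolese, Iftimie and Schonbek \cite[Theorem 2.2]{BBIS} proved that if $\Delta^{-1}f$ is small in $L^{3,\infty}$, then \eqref{SNS} has a small solution in $L^{3,\infty}$. For $\frac32<p\le\infty$ this solution lies in $L^p$ exactly when $\Delta^{-1}\P f$ does, where $\P$ is the Leray projector. Smallness can be measured in other critical spaces: Morrey spaces \cite{KY}, the capacitary space of Phan and Phuc \cite{PP}, or Besov spaces \cite{KKS}. All these results are perturbative. For large $f\in\dot H^{-1}$, Leray's method \cite{Leray,Galdi} gives a solution in $L^6$, but no lower exponent.

Steady solutions outside the energy class have been produced by convex integration. Luo \cite{Luo} obtained them on the torus in dimension at least four. Cheskidov and Hou \cite{CH} and Fujii \cite{Fujii} obtained singular solutions in Besov spaces of negative order. The closest result to ours is due to Zhao \cite{Zhao}, who constructed compactly supported solutions in $L^2(\R^3)$ with $f=0$. His construction depends on a logarithmic gain at the exponent $2$. To our knowledge, no nonzero solution in $L^p(\R^3)$ with $f=0$ was known for any $p>2$. There is none for $p=3$ (see \cite{KK,CJL}). We reach every $p<3$, and every force compatible with that exponent.

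\medskip
The idea of cancelling a stress error by adding building blocks comes from convex integration \cite{DS,BV,Luo,Zhao}. Our block, however, is an exact solution of the viscous equations, and for $p>2$ we replace the iteration by a minimization. The block is a limit of flows driven by two opposite concentrated forces which approach each other while their strength grows. It was suggested by Schneider's formal analysis \cite{Schneider} of a laminar jet issuing from a wall, whose momentum flux decays only very slowly. Small flows with several point forces are constructed in \cite{BP}; the forces needed here are not small.

The main estimate for these flows is proved by contradiction, through a vanishing viscosity limit and the Bernoulli function, in the tradition of Leray \cite{Leray} and of Korobkov, Pileckas and Russo \cite{KPR}. We also adapt the trace estimate of Lopes Filho, Nussenzveig Lopes and Xin \cite{LNX} for mirror-symmetric flows, and the radial test fields of Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR} and of Jiu and Xin \cite{JX}.

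\medskip
After the notation below, Section~\ref{sec:Lp} contains the $L^p$ theory. Section~\ref{sec:W} constructs the singular flow and describes its pointwise behavior. Section~\ref{sec:conc} proves the estimate on which that construction depends. The last two sections do not use Section~\ref{sec:Lp}.

\subsection{Notations}

\subsubsection{Spaces and operators}
We write $\|\cdot\|_p$ for the $L^p(\R^3)$ norm and $B_R$ for the ball of radius $R$ about the origin. The maximal operator is $\cM$, and $\cM_2g=(\cM|g|^2)^{1/2}$. We fix a radial nonincreasing $\eta\in C_c^\infty(B_1)$ of integral one and put $\eta_\ell=\ell^{-3}\eta(\cdot/\ell)$. We also fix an even $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$.

For a matrix field $F$ let
\[
\cS F=\Delta^{-1}\P\dv F=m*F .
\]
The kernel $m$ is homogeneous of degree $-2$ and smooth away from $0$, and $\cS(\varphi I)=0$ for scalar $\varphi$. For $1\le r<3$ the operator $\cS$ maps $L^r$ to $L^{3r/(3-r),\infty}$. For $1<r<3$ the operator $\nabla\cS$ is bounded on $L^r$.

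We use twice the iteration lemma \cite[Chapter V, Lemma 3.1]{Giaquinta}: if $Y\ge0$ is bounded on $[s_0,s_1]$ and
\begin{equation}\label{iter}
Y(s)\le\tfrac12Y(s')+A(s'-s)^{-N}\qquad(s_0\le s<s'\le s_1),
\end{equation}
then $Y(s_0)\le C_NA(s_1-s_0)^{-N}$.

\subsubsection{Symmetric fields}
Let $(\rho,\theta,z)$ be cylindrical coordinates, with $e_z=e_3$. We call a vector field \emph{symmetric} if $u=u_\rho(\rho,z)e_\rho+u_z(\rho,z)e_z$, with $u_\rho$ even and $u_z$ odd in $z$. Then $u(-x)=-u(x)$ and
\[
\curl u=\omega e_\theta,\qquad \omega=\partial_zu_\rho-\partial_\rho u_z,\qquad \Omega:=\omega/\rho .
\]
If $u$ is smooth, $\Omega$ is a smooth function on $\R^4\times\R$, radial in the first variable and odd in $z$. The Laplacian of $\R^5$ acts on it as $\Delta_5=\partial_\rho^2+3\rho^{-1}\partial_\rho+\partial_z^2$. A smooth symmetric solution with viscosity $\nu$ and force $f=f_ze_z$ satisfies
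\begin{equation}\label{Om}
u\cdot\nabla\Omega-\nu\Delta_5\Omega=-\rho^{-1}\partial_\rho f_z .
\end{equation}
Outside the support of $f$, its Bernoulli function $\Phi=P+\frac12|u|^2$ satisfies
\begin{equation}\label{Ber}
\nabla\Phi=\omega\,u\times e_\theta+\nu\Delta u,\qquad \nu\Delta\Phi-u\cdot\nabla\Phi=\nu\omega^2 .
\end{equation}

\section{Solutions in $L^p(\R^3)$ without smallness}\label{sec:Lp}

Let $2\le p<3$ and $r=p/2$. If \eqref{SNS} has a solution in $L^p$, the equation itself shows that, for some distribution $\pi$,
\begin{equation}\label{force}
f=-\Delta U_0+\dv F+\nabla\pi,\qquad U_0\in L^p,\quad\dv U_0=0,\quad F=F^T\in L^r .
\end{equation}
Our main result is that there is no other obstruction.

\begin{theorem}\label{main}
Let $2\le p<3$.
\begin{enumerate}
\item[(i)] The system \eqref{SNS} has a solution in $L^p$ if and only if $f$ has the form \eqref{force}.
\item[(ii)] In that case there is a solution with
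\[
\|U\|_p\le C_p\bigl(\|U_0\|_p+\|F\|_{p/2}^{1/2}\bigr).
\]
If $p=2$, one can also make $\|U-U_0\|_1$ arbitrarily small.
\item[(iii)] The solutions in $L^p$ form a closed subset of $L^p$ without isolated points. In particular, for each force \eqref{force} there are uncountably many.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $U_0=-\Delta^{-1}\P f$ and $\bar p=\max(p,2)$.
\begin{enumerate}
\item[(a)] If $1\le p<3$ and $U_0\in L^p\cap L^{\bar p}$, then \eqref{SNS} has a solution in $L^p\cap L^{\bar p}$.
\item[(b)] Let $\frac32<p<3$ and let $U_0\in L^{3,\infty}$ have any size. Then \eqref{SNS} has a solution in $L^p\cap L^{\bar p}$ if and only if $U_0\in L^p$.
\end{enumerate}
\end{corollary}

\begin{remark}
For $2<p<3$, condition \eqref{force} says that, up to a gradient, $f\in\dot H^{-2}_p+\dot H^{-1}_{p/2}$. Part (b) of the corollary is the criterion of \cite[Theorem 2.2]{BBIS} with the smallness hypothesis removed. Our solutions may be singular even for smooth $f$, and they are not claimed to lie in $L^{3,\infty}$. This is why part (a) for $p\le\frac32$ is consistent with the non-existence result in \cite[Section 3]{BBIS}, which concerns the small solution. For $p=2$ and $f=0$, the existence of uncountably many solutions is due to Zhao \cite{Zhao}.
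\end{remark}

\begin{remark}
Theorem~\ref{main} does not extend to $p=3$. A solution in $L^3$ with $f=0$ is smooth \cite{KK} and then zero \cite{CJL}, so (iii) fails. We do not know whether (i) alone holds for $p\ge3$. In that range we do not remove the smallness hypothesis of \cite{BBIS}.
\end{remark}

We need the field $W$ of Theorem~\ref{thmW} below, through the following properties. It is odd, it belongs to $L^p$ for $2\le p<3$, and
\begin{equation}\label{Wprop}
\begin{gathered}
W=\cS(W\otimes W),\qquad |\nabla^kW(x)|\le C|x|^{-2-k}\quad(k=0,1,2),\\
\int W\otimes W=q_0I+q\,e_3\otimes e_3,\qquad q\ne0 .
\end{gathered}
\end{equation}
For a unit vector $e$, let $W^e$ be $W$ rotated so that its axis is $e$, and let $Q_e=q_0I+q\,e\otimes e$. Put
\[
\Gamma_\ell(y)=|y|^{-2}(1+|y|/\ell)^{-2}.
\]
This function is radially decreasing, so for $1\le s<\frac32$
\begin{equation}\label{Gam}
\int\Gamma_\ell^s=C\ell^{3-2s},\qquad \Gamma_\ell^s*|g|\le C\ell^{3-2s}\cM g .
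\end{equation}

\begin{lemma}\label{block}
Let $x\in\R^3$, $|e|=1$ and $0<a\le\ell$. There are a field $w$ and a symmetric matrix field $G$ such that $w=\cS(w\otimes w-G)$, $\|w\|_p^p\le Ca^{3-p}$, and
\[
|w(y)|\le Ca\,\Gamma_\ell(y-x),\qquad |G(y)-aQ_e\eta_\ell(y-x)|\le Ca^2\ell^{-2}\Gamma_\ell(y-x).
\]
\end{lemma}

\begin{proof}
Take $x=0$. Let $W_a=a^{-1}W^e(\cdot/a)$ and $T=W_a\otimes W_a$, and define
\[
w=W_a-\eta_\ell*W_a,\qquad G=\eta_\ell*T+w\otimes w-T .
\]
Since $W_a=\cS T$, the identity holds. The $L^p$ bound follows by scaling.

We have $|\nabla^kW_a|\le Ca|y|^{-2-k}$. Hence $|\eta_\ell*W_a|\le Ca(\ell+|y|)^{-2}$. For $|y|\ge2\ell$, Taylor's formula and the evenness of $\eta$ give $|w|\le Ca\ell^2|y|^{-4}$. This proves the bound on $w$, and also $|w\otimes w-T|\le Ca^2\ell^{-2}\Gamma_\ell$.

The tensor $T$ is even, $|T|\le Ca^2|y|^{-4}$ and $\int T=aQ_e$. For $|y|\ge2\ell$ we get $|\eta_\ell*T|\le Ca^2|y|^{-4}$. For $|y|\le2\ell$ we write
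\[
\eta_\ell*T(y)-aQ_e\eta_\ell(y)=\frac12\int\bigl(\eta_\ell(y-y')+\eta_\ell(y+y')-2\eta_\ell(y)\bigr)T(y')\,dy' .
\]
This is at most $Ca^2\ell^{-3}\int\min(1,|y'|^2/\ell^2)|y'|^{-4}dy'\le Ca^2\ell^{-4}$.
\end{proof}

Fix $U_0$ and $F$ as in \eqref{force}. Call a pair $(U,E)$ \emph{admissible} if $U\in L^p$, $E=E^T\in L^r$ and
\[
U=U_0+\cS(U\otimes U-F-E).
\]
By Liouville's theorem for harmonic functions, $U\in L^p$ solves \eqref{SNS} exactly when $(U,0)$ is admissible. Suppose that $(U,E)$ is admissible and that $w=\cS(w\otimes w-G)$, with $w\in L^p$ and $G=G^T\in L^r$. Expanding the square shows that
\begin{equation}\label{move}
(U+w,\ E+G+U\otimes w+w\otimes U)\quad\text{is admissible.}
\end{equation}

\begin{proposition}\label{correct}
If $(\bar U,\bar E)$ is admissible, then \eqref{SNS} has a solution $U$ with
\begin{equation}\label{open}
\|U-\bar U\|_p^p\le C_p\bigl(\|\bar E\|_r^r+\|\bar E\|_r^{3-p}\|\bar U\|_p^{3p-6}\bigr).
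\end{equation}
If $p=2$, one can also make $\|U-\bar U\|_1$ arbitrarily small.
\end{proposition}

\begin{proof}[Proof for $2<p<3$]
We may assume $\bar E\ne0$. Note that $1<r<\frac32$, so the conjugate exponent satisfies $r'>3$.

\emph{Step 1: a minimization problem.}
Limits of bounded, weakly convergent sequences of admissible pairs $(U_j,E_j)$ are admissible. Indeed, $U_j-U_0$ is bounded in $W^{1,r}_\loc$, so a subsequence converges almost everywhere. Hence $U_j\otimes U_j$ converges weakly in $L^r$ to the square of the limit. It follows that for $0<\lambda\le1$ the minimum
\[
J(\lambda)=\min\bigl\{\lambda^{-1}\|E\|_r^r+\|U-\bar U\|_p^p\ :\ (U,E)\text{ admissible}\bigr\}
\]
is attained. Let $(U,E)$ be a minimizer and put
\[
V=U-\bar U,\qquad \phi=|E|^{r-2}E\in L^{r'},\qquad k=|\phi||U|+\lambda|V|^{p-1}\in L^{p'} .
\]
Compare it with \eqref{move}, using the inequalities
\[
|E+G|^r\le|E|^r+r\phi:G+C|G|^r,\qquad |V+w|^p\le|V|^p+C|V|^{p-1}|w|+C|w|^p .
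\]
We obtain
\begin{equation}\label{var}
0\le r\int\phi:G+C\int k|w|+C\|G\|_r^r+C\bigl\||U||w|\bigr\|_r^r+C\lambda\|w\|_p^p .
\end{equation}

\emph{Step 2: infinitesimal variations.}
For a symmetric $\tau\in C_c^\infty$, take $w=-t\cS\tau$ and $G=t\tau+w\otimes w$ in \eqref{var}. Letting $t\to0^\pm$ gives
\[
\Bigl|\int\phi:\tau\Bigr|\le C\int k\,|\cS\tau| .
\]
The choice $\tau=\varphi I$ shows that $\phi$ is trace-free. Next replace $\tau$ by $\tau-\eta_\ell*\tau$. Since $|m-\eta_\ell*m|\le C\Gamma_\ell$, we find that almost everywhere, for all $\ell\in2^{\mathbb Z}$,
\begin{equation}\label{osc}
|\phi-\eta_\ell*\phi|\le C\,\Gamma_\ell*k\le C\ell\,\cM k .
\end{equation}

\emph{Step 3: insertion of one block.}
Fix $x$ and $0<a\le\ell$, with $\ell\in2^{\mathbb Z}$. The matrix $A=\eta_\ell*\phi(x)$ is symmetric and trace-free, and $q\ne0$. So an eigenvector $e$ for its largest or its smallest eigenvalue satisfies $Q_e:A\le-c|A|$. Insert the pair $(w,G)$ of Lemma~\ref{block} in \eqref{var} and divide by $a$. By \eqref{Gam} and \eqref{osc}, at almost every $x$,
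\begin{equation}\label{point}
|\phi|\le C\Bigl[\frac a\ell\,\cM\phi+\ell\,\cM k+\Bigl(\frac a{\ell^3}\Bigr)^{r-1}\bigl(1+\ell^r\cM|U|^r\bigr)+\lambda a^{2-p}\Bigr].
\end{equation}

Let $H\in L^p$ be any positive function with $H\ge\cM_2(|U|+|V|)$. As $r<2$ and $p-1<2$, H\"older's inequality gives
\[
\cM|U|^r\le H^r,\qquad \cM k\le H\cM_2\phi+\lambda H^{p-1}.
\]
For $0<\delta<1$, choose $\ell$ and $a$, depending on $x$, by
\[
\delta/2<\ell H\le\delta,\qquad a=\lambda^{1/(3r-3)}\ell^3H^2 .
\]
Then $a/\ell\le\delta^2$. Since $p-2=2(r-1)$, we have
\[
(a/\ell^3)^{r-1}=\lambda^{1/3}H^{p-2},\qquad \lambda a^{2-p}\le C_\delta\lambda^{1/3}H^{p-2}.
\]
So \eqref{point} becomes
\[
|\phi|\le C\delta\,\cM_2\phi+C_\delta\lambda^{1/3}H^{p-2}.
\]
The operator $\cM_2$ is bounded on $L^{r'}$ and on $L^p$, and $(p-2)r'=p$. Take $L^{r'}$ norms and fix $\delta$ small enough to absorb the first term. Taking the infimum over $H$, we conclude that
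\begin{equation}\label{gain}
\|E\|_r^r\le C\lambda^\kappa\bigl(\|\bar U\|_p^p+\|V\|_p^p\bigr),\qquad \kappa=r'/3>1 .
\end{equation}
The inequality $\kappa>1$ is equivalent to $p<3$.

\emph{Step 4: the limit $\lambda\to0$.}
Use the minimizer for $\lambda$ as a competitor for $\lambda/2$. By \eqref{gain},
\[
J(\lambda/2)\le J(\lambda)+\lambda^{-1}\|E\|_r^r\le J(\lambda)+C\lambda^{\kappa-1}\bigl(\|\bar U\|_p^p+J(\lambda)\bigr).
\]
The numbers $(2^{-j}\lambda_0)^{\kappa-1}$ are summable in $j$, and $J(\lambda_0)\le\lambda_0^{-1}\|\bar E\|_r^r$. Hence, for $0<\lambda_0\le1$,
\[
\sup_{j\ge0}J(2^{-j}\lambda_0)\le C\bigl(\lambda_0^{-1}\|\bar E\|_r^r+\lambda_0^{\kappa-1}\|\bar U\|_p^p\bigr).
\]
For $\lambda_0^\kappa=\min(1,\|\bar E\|_r^r/\|\bar U\|_p^p)$ this is bounded by the right side of \eqref{open}. The minimizers for $\lambda=2^{-j}\lambda_0$ are therefore bounded in $L^p$, and their stresses tend to zero in $L^r$. By Step 1, a weak limit is the required solution.
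\end{proof}

\begin{proof}[Proof for $p=2$]
We claim that for every admissible $(U,E)$ and every $\delta>0$ there is an admissible $(U+w,E')$ with
\[
\|E'\|_1+\|w\|_1\le\delta,\qquad \|w\|_2^2\le C\|E\|_1+\delta .
\]
Repeated use of the claim with $\delta=4^{-j}\delta_0$, where $\delta_0\le\|\bar E\|_1$ is small, gives corrections which are summable in $L^1\cap L^2$. This proves the proposition.

To prove the claim, approximate $E$ by a compactly supported simple function and diagonalize its values. Since $q\ne0$, shifting the eigenvalues by a multiple of $I$ gives
\[
E=E_1+\varphi I-T,\qquad T=\sum_i\varrho_iQ_{v_i},\qquad \|E_1\|_1\le\delta/2 .
\]
Here the sum is finite, the $v_i$ are unit vectors, and the $\varrho_i\ge0$ are bounded with compact support. The function $\varrho=\sum\varrho_i$ satisfies $\|\varrho\|_1\le C\|E\|_1$. We discard $\varphi I$, which $\cS$ annihilates, and assume $\varrho\ne0$.

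Choose $N$ independent pairs $(x_j,e^j)$ with law $\|\varrho\|_1^{-1}\sum_i\varrho_i\,dx\otimes\delta_{v_i}$. Let $(w_j,G_j)$ be the corresponding blocks of Lemma~\ref{block}, with $a=\|\varrho\|_1/N\le\ell$. Apply \eqref{move} with
\[
w=\sum_jw_j,\qquad G=\sum_jG_j+\sum_{i\ne j}w_i\otimes w_j .
\]
We have $\sum_j\mathbb E|w_j|\le C\Gamma_\ell*\varrho$. By independence and \eqref{Gam},
\[
\mathbb E\int\Bigl(|w|+|U||w|+\sum_{i\ne j}|w_i||w_j|\Bigr)\le C\ell\bigl(\|\varrho\|_1+\|U\|_2\|\varrho\|_2+\ell\|\varrho\|_2^2\bigr).
\]
The sum $\sum G_j$ differs from $\sum aQ_{e^j}\eta_\ell(\cdot-x_j)$ by at most $CNa^2/\ell$ in $L^1$. The latter sum has mean $\eta_\ell*T$ and is supported in a fixed compact set. For fixed $\ell$ its variance is uniformly $O(1/N)$.

Take $\ell$ small and then $N$ large. The expectation displayed above and $\mathbb E\|\sum G_j-T\|_1$ are then as small as we wish, so some outcome makes all these errors small. Finally $\sum\|w_j\|_2^2\le CNa=C\|\varrho\|_1$, and the claim follows.
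\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The pair $(U_0,U_0\otimes U_0-F)$ is admissible, so Proposition~\ref{correct} gives (i) and (ii).

The solution set is closed by the continuity of $\cS$. Let $U$ be a solution and $w=a^{-1}W((\cdot-y)/a)$. By \eqref{move} with $G=0$, the pair $(U+w,U\otimes w+w\otimes U)$ is admissible. Its stress tends to zero in $L^r$ as $|y|\to\infty$. By \eqref{open}, there are solutions whose distance from $U$ tends to $a^{3/p-1}\|W\|_p$. This number is positive and tends to zero with $a$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), apply the theorem with exponent $\bar p$ and $F=0$. When $p<2$, use that $U-U_0\in L^1\cap L^2$.

The ``if'' part of (b) follows, because $L^p\cap L^{3,\infty}\subset L^{\bar p}$. Conversely, let $U\in L^p\cap L^{\bar p}$ be a solution. Then $U-U_0=\cS(U\otimes U)\in L^{s,\infty}$ with $s=3\bar p/(6-\bar p)<p$. Thus
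\[
|\{|U_0|>t\}|\le\min\bigl(|\{|U|>t/2\}|+Ct^{-s},\ Ct^{-3}\bigr).
\]
Multiply by $t^{p-1}$ and integrate, using the first bound for $t<1$ and the second for $t>1$. This gives $U_0\in L^p$.
\end{proof}

\section{Pointwise behavior of a flow with one singular point}\label{sec:W}

\begin{theorem}\label{thmW}
There is a symmetric field $W$, smooth on $\R^3\setminus\{0\}$, with $\|W\|_2=1$, which solves \eqref{SNS} with $f=0$ in all of $\R^3$ and has the following properties.
\begin{enumerate}
\item[(i)] For $k=0,1,2$ and every $\delta>0$,
\[
|\nabla^kW(x)|\le C_\delta|x|^{-1-k-\delta}\ \ (0<|x|\le1),\qquad |\nabla^kW(x)|\le C|x|^{-2-k}\ \ (x\ne0).
\]
In particular $W\in L^p$ for all $\frac32<p<3$.
\item[(ii)] The matrix $Q=\int W\otimes W$ equals $q_0I+q\,e_3\otimes e_3$ with $q\ne0$, and
\[
W(x)=m(x):Q+O(|x|^{-3}\log|x|)\qquad\text{as }|x|\to\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
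An isolated singularity is removable if the velocity is $o(|x|^{-1})$ or lies in $L^3$ near it \cite{CK,KK}. Landau's solutions, which are homogeneous of degree $-1$, are singular, but they are driven by a Dirac mass (see \cite{Sverak,MT}). The singularity of $W$ carries no force. It is not removable, since otherwise the energy identity would give $W=0$. We do not assert that $W=O(|x|^{-1})$, so the theorem does not decide \v{S}ver\'ak's question \cite{Sverak} whether all such solutions are Landau's. It shows that the answer is negative if $O(|x|^{-1})$ is weakened at the origin to $O(|x|^{-1-\delta})$ for every $\delta>0$.
\end{remark}

We first record that \emph{smooth} solutions are controlled polynomially by their local energy. The argument is standard.

\begin{lemma}\label{reg}
Let $u$ be a smooth solution of \eqref{SNS} near $\overline{B_2}$, and let $A=\|u\|_{L^2(B_2)}+\|f\|_{C^1(B_2)}$. Then $\|u\|_{C^2(B_1)}\le C(A+A^N)$, where $C$ and $N$ are absolute constants.
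\end{lemma}

\begin{proof}
Let $\frac32\le s<s'\le2$, $d=s'-s$ and $Y(s)=\int_{B_s}|\nabla u|^2$. Let $\chi$ be a cutoff between $B_s$ and $B_{s'}$. Bogovskii's operator on $B_{s'}$ \cite[Chapter III]{Galdi} gives a field $v$, vanishing on the boundary, with
\[
\dv v=u\cdot\nabla\chi^2,\qquad \|\nabla v\|_j\le Cd^{-1}\|u\|_{L^j(B_{s'})}\quad(j=2,3).
\]
Testing the equation with $\chi^2u-v$ yields
\[
Y(s)\le Cd^{-1}\bigl(AY(s')^{1/2}+\|u\|_{L^3(B_{s'})}^3+A^2\bigr).
\]
Now $\|u\|_{L^3(B_{s'})}^3\le CA^{3/2}(Y(s')+A^2)^{3/4}$. Hence $Y(s)\le\frac12Y(s')+Cd^{-4}(A^2+A^6)$, and \eqref{iter} bounds $u$ in $H^1(B_{3/2})$. The interior estimates for the Stokes system \cite[Chapter 2]{Tsai} then give in turn bounds in $W^{1,3}$, $W^{1,6}$, $C^{1,1/2}$ and $C^{2,1/2}$ on smaller balls. Each is polynomial in $A$, without constant term.
\end{proof}

By scaling, if $u$ is smooth and $f=0$ on the closed ball $B(x,|x|/2)$, then for $k\le2$
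\begin{equation}\label{scaled}
|x|^{1+k}|\nabla^ku(x)|\le C(A+A^N),\qquad A^2=|x|^{-1}\int_{B(x,|x|/2)}|u|^2 .
\end{equation}

For $0<\ep<\frac14$ consider the pair of opposite forces
\[
f_\ep(x)=\bigl(\eta_{\ep^2}(x-\ep e_3)-\eta_{\ep^2}(x+\ep e_3)\bigr)e_3 .
\]
We adjust its strength so that the flow has unit energy.

\begin{lemma}\label{approx}
There are $b_\ep>0$ and a smooth symmetric solution $u_\ep$ of \eqref{SNS} with force $b_\ep f_\ep$ such that $\|u_\ep\|_2=1$, its vorticity satisfies $\omega\ge0$ in $\{z>0\}$, and
\begin{equation}\label{far}
|\nabla^ku_\ep(x)|\le C|x|^{-2-k}\qquad(|x|\ge1,\ k\le2),
\end{equation}
with $C$ independent of $\ep$.
\end{lemma}

\begin{proof}
Let $\mathcal X\subset L^2$ be the space of continuous symmetric fields with finite norm $\sup(1+|x|)^{7/4}|u|$. For $u\in\mathcal X$, the field $\cS(u\otimes u)$ is symmetric, H\"older continuous and $O(|x|^{-2})$, uniformly on bounded sets of $\mathcal X$. So $u\mapsto\cS(u\otimes u)$ is continuous and compact on $\mathcal X$. Since $f_\ep$ has mean zero, $v_\ep=-\Delta^{-1}\P f_\ep$ satisfies $|v_\ep|\le C\ep|x|^{-2}$ for $|x|\ge1$. We solve in $\mathcal X$
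\begin{equation}\label{fix}
u=b\,v_\ep+\cS(u\otimes u),\qquad b\ge0 .
\end{equation}

Let $u$ be a solution with $\|u\|_2\le1$. It is bounded, hence smooth. Let $X\in C_c^\infty(B_2)$ be divergence-free and equal to $(-x_1,-x_2,2x_3)$ on $B_1$. Testing with $RX(\cdot/R)$ gives, for $2\ep\le R\le1$,
\begin{equation}\label{strength}
4b\ep\le C\Bigl(\|u\|_{L^2(B_{2R})}^2+R^{1/2}\|u\|_{L^2(B_{2R})}\Bigr).
\end{equation}
In particular $b\ep\le C$. By \eqref{scaled}, $|u|\le C|x|^{-3/2}$ for $|x|\ge1$. In the integral defining $\cS(u\otimes u)(x)$, use this bound where $|y-x|\le|x|/2$, and $\|u\|_2\le1$ elsewhere. This gives $|u|\le C|x|^{-2}$ for $|x|\ge2$, and then \eqref{scaled} gives \eqref{far}. Together with Lemma~\ref{reg} near the origin, this shows that $\|u\|_{\mathcal X}<L$ for some $L=L(\ep)$.

Let $\mathcal O=\{u\in\mathcal X:\|u\|_2<1,\ \|u\|_{\mathcal X}<L\}$. For $0\le t\le1$, a solution of $u=t\cS(u\otimes u)$ in $\overline{\mathcal O}$ vanishes, by the energy identity; the decay just proved, applied to $tu$, justifies it. So the Leray--Schauder degree of \eqref{fix} in $\mathcal O$ is one for $b=0$. For large $b$ there is no solution in $\overline{\mathcal O}$. Hence some $b>0$ admits a solution on $\partial\mathcal O$, and by the choice of $L$ it has $\|u\|_2=1$.

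Finally, the right side of \eqref{Om} is nonnegative in $\{z>0\}$, because $\eta$ is radially nonincreasing. The function $\Omega$ vanishes on $\{z=0\}$ and tends to zero at infinity by \eqref{far}. The maximum principle in $\R^5$ gives $\Omega\ge0$ for $z>0$.
\end{proof}

The difficulty is to prevent the energy of $u_\ep$ from collapsing to the origin as $\ep\to0$. The following estimate is proved in Section~\ref{sec:conc}.

\begin{proposition}\label{morrey}
For every $0<\alpha<1$,
\[
\limsup_{\ep\to0}\ \sup_{R>0}\ R^{\alpha-1}\int_{B_R}|u_\ep|^2<\infty .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thmW}]
By \eqref{scaled}, a sequence $u_\ep$ converges in $C^1_\loc(\R^3\setminus\{0\})$, as $\ep\to0$, to a symmetric field $W$. By Proposition~\ref{morrey} and \eqref{far}, it also converges in $L^2(\R^3)$. Hence $\|W\|_2=1$, and
\[
\int_{B_R}|W|^2\le C_\alpha R^{1-\alpha}\qquad(R>0,\ 0<\alpha<1).
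\]
Letting $\ep\to0$ and then $R\to0$ in \eqref{strength} shows that $b_\ep\ep\to0$. So $b_\ep f_\ep\to0$ in distributions. Thus $W$ solves the unforced system in $\R^3$, and $W=\cS(W\otimes W)$. Away from the origin $W$ is locally bounded, hence smooth. Applying \eqref{scaled} to $W$ gives (i): near the origin $A\le C_\alpha|x|^{-\alpha/2}$ with $\alpha$ arbitrarily small, and at infinity $A\le C|x|^{-1}$.

The form of $Q$ follows from the symmetry. The expansion in (ii) is that of \cite[Theorem 3.1]{BBIS}. The region $|y|\ge|x|/2$ contributes $O(|x|^{-3})$ to $\int(m(x-y)-m(x)):W\otimes W\,dy$. In the remaining region one uses $|m(x-y)-m(x)|\le C|y||x|^{-3}$.

It remains to show that $q\ne0$. Let $\Omega$ now refer to $W$. It is nonnegative in $\{z>0\}$. It is not identically zero: otherwise, as $\nabla W\in L^1_\loc$, the field $W$ would be harmonic in $\R^3$ and would vanish. By the strong maximum principle and Hopf's lemma, $\Omega\ge c_Rz$ on each hemisphere $\{|x|=R,\ z>0\}$, with $c_R>0$.

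Let $h=z|x|^{-21/4}$. Then $\Delta_5h=\frac{21}{16}z|x|^{-29/4}$. Since $W_z$ is odd in $z$, part (i) gives $|W_z|\le Cz|x|^{-3}$, and so $|W\cdot\nabla h|\le Cz|x|^{-33/4}$. Hence $h$ is a subsolution of \eqref{Om} in $\{z>0,\ |x|>R\}$ for large $R$. By comparison,
\[
\Omega(0,z)\ge cz^{-17/4}\qquad(z>R).
\]
If $q=0$, then $m:Q=0$ and $W=O(|x|^{-5/2})$. Then \eqref{scaled} gives $\nabla^2W=O(|x|^{-9/2})$, so $\Omega(0,z)=O(z^{-9/2})$. This is a contradiction.
\end{proof}

\section{Non-concentration of the energy}\label{sec:conc}

We prove Proposition~\ref{morrey}. Suppose that, along some sequence $\ep_n\to0$, the supremum $N_n$ in its statement tends to infinity. It is attained at a radius $R_n$, and $R_n\le1$ for large $n$ because $\|u_{\ep_n}\|_2=1$. Put
\[
\nu_n=(R_n^\alpha/N_n)^{1/2}\to0,\qquad u_n(x)=\nu_nR_nu_{\ep_n}(R_nx).
\]
Then
\begin{equation}\label{NSnu}
-\nu_n\Delta u_n+\dv(u_n\otimes u_n)+\nabla P_n=f_n,
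\end{equation}
\begin{equation}\label{norm}
\int_{B_R}|u_n|^2\le R^{1-\alpha}\quad(R>0),\qquad\int_{B_1}|u_n|^2=1 .
\end{equation}
About the force we need only that $f_n=f_{n,z}e_z$, that $zf_{n,z}\ge0$, and that $f_n$ is supported in the cone $\{\rho\le2\ep_n|z|\}$. By \eqref{far}, for each $n$ we can normalize the pressure so that $|u_n|^2+|\nabla u_n|+|P_n|=O(|x|^{-3})$. This justifies the integrations by parts at infinity below.

Along a subsequence, $u_{n,\rho}^2\,dx$ and $u_{n,z}^2\,dx$ converge weakly to measures $\mu_\rho$ and $\mu_z$. Their sum $\mu$ satisfies
\[
\mu(B_R)\le R^{1-\alpha},\qquad\mu(\overline{B_1})\ge1 .
\]
We shall prove that $\mu=0$. Steps 1--3 show that the Bernoulli function is asymptotically nonpositive off the axis. Step 4 deduces that $\mu$ is carried by the axis, and Step 5 treats the axis.

We usually omit the index $n$. Let $\Pi=\{(\rho,z):\rho>0\}$. On any compact subset of $\Pi$, the force vanishes for large $n$.

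\subsection*{Step 1: $\omega$ is bounded in $L^1_\loc(\Pi)$}
On the plane $z=0$ we have $\omega=0$ and $\partial_z\omega\ge0$. There \eqref{Ber} gives $\partial_\rho\Phi=\nu\partial_z\omega\ge0$. Since $\Phi$ tends to zero at infinity,
\begin{equation}\label{plane}
\Phi=P+\tfrac12u_\rho^2\le0\qquad\text{on }\{z=0\}.
\end{equation}
Given $\chi\in C_c^\infty(0,\infty)$, set
\[
\varphi=\zeta(z/\rho)\int_0^\rho\chi(t)^2t\,dt,\qquad X=\rho^{-1}(-\partial_z\varphi\,e_\rho+\partial_\rho\varphi\,e_z).
\]
This field is divergence-free, equals $\chi^2e_z$ for $|z|\le\rho$, and satisfies $|\nabla^kX|\le C(1+|x|)^{-2-k}$. For large $n$ its support misses that of the force. Test \eqref{NSnu} with $X$ in the half-space $\{z>0\}$, and use $\partial_zu_z=-\rho^{-1}\partial_\rho(\rho u_\rho)$ on the plane:
\[
-\int_{z=0}P\chi^2=\int_{z>0}\bigl(u\otimes u:\nabla X+\nu\,u\cdot\Delta X\bigr)-2\nu\int_{z=0}u_\rho\chi\chi' .
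\]
The volume integral is bounded, by \eqref{norm}. By \eqref{plane} and the Cauchy--Schwarz inequality, $\int_{z=0}u_\rho^2\chi^2\le C$.

Now let $0\le\psi\in C_c^\infty(\Pi)$. Then
\[
\int_{z>0}\omega\psi\,d\rho\,dz=-\int_{z=0}u_\rho\psi\,d\rho+\int_{z>0}(u_z\partial_\rho\psi-u_\rho\partial_z\psi)\,d\rho\,dz\le C .
\]
Since $\omega$ is odd in $z$ and nonnegative for $z>0$, the claim follows.

\subsection*{Step 2: $\nu\Delta u\to0$ in $L^2_\loc(\Pi)$}
Let $D_s$, for $s_0\le s\le2s_0$, be concentric discs of radius $s$, with $\overline{D_{2s_0}}\subset\Pi$. Integrals in this step are taken in the $(\rho,z)$ plane. Put
\[
Y(s)=1+\int_{D_s}|\nabla\Omega|^2 .
\]
By Step 1 and Poincar\'e's inequality, $\int_{D_s}\Omega^2\le CY(s)$. Let $s<s'$ and $d=s'-s$. Interior estimates for $-\Delta u=\curl(\rho\Omega e_\theta)$ give $\|u\|_{H^2(D_{s+d/2})}^2\le Cd^{-4}Y(s')$. So there is a circle $S=\partial D_\sigma$, with $s<\sigma<s+d/2$, on which
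\[
\int_S\bigl(|\Omega|+|u|^2\bigr)\le Cd^{-1},\qquad\int_S\bigl(|\nabla\Omega|^2+|\nabla u|^2+|\nabla^2u|^2\bigr)\le Cd^{-5}Y(s').
\]
On $S$ we use the one-dimensional Gagliardo--Nirenberg inequalities
\[
\|\Omega\|_{L^2}^2\le C\|\Omega\|_{L^1}^{4/3}\|\nabla\Omega\|_{L^2}^{2/3}+C\|\Omega\|_{L^1}^2,\qquad\|u\|_{L^\infty}\le C\|u\|_{L^2}^{3/4}\|u\|_{H^2}^{1/4}.
\]
Writing $N$ for absolute exponents, which may change from line to line, we get
\[
\int_S\Omega^2\le Cd^{-N}Y(s')^{1/3},\qquad\sup_S|u|\le Cd^{-N}Y(s')^{1/8}.
\]
Multiply \eqref{Om} by $\rho\Omega$ and integrate over $D_\sigma$. Since $\rho u$ is divergence-free in the $(\rho,z)$ plane,
\[
\nu\int_{D_\sigma}|\nabla\Omega|^2\le C\int_S\bigl(\Omega^2|u|+\nu|\Omega||\nabla\Omega|+\nu\Omega^2\bigr).
\]
Therefore
\[
Y(s)\le Cd^{-N}\bigl(\nu^{-1}Y(s')^{11/24}+Y(s')^{2/3}\bigr)\le\tfrac12Y(s')+Cd^{-N}\nu^{-24/13}.
\]
By \eqref{iter}, $\nu^2Y(s_0)\le C\nu^{2/13}\to0$. As $|\Delta u|\le C(|\nabla\Omega|+|\Omega|)$ on the disc, the claim follows.

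\subsection*{Step 3: $\limsup\Phi\le0$, locally uniformly in $\Pi$}
Fix $\kappa>0$. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,\kappa]$ and $\beta=1$ on $[2\kappa,\infty)$. For $z\ge0$ put
\[
g=\beta(\Phi),\qquad\gamma=\beta'(\Phi)\,\omega\ge0,
\]
and extend both by zero to $z<0$. By \eqref{plane} they are smooth in $\Pi$. By \eqref{Ber} and Step 2,
\begin{equation}\label{gradg}
\nabla g=\gamma\,u\times e_\theta+o(1)\qquad\text{in }L^2_\loc(\Pi).
\end{equation}
Since $u$ is bounded in $L^2_\loc$, it follows that in $L^1_\loc(\Pi)$
\begin{equation}\label{divcurl}
\dv(gu)=o(1),\qquad\curl(gu)=\bigl(g\omega+\gamma|u|^2\bigr)e_\theta+o(1).
\end{equation}
Both $g\omega$ and $\gamma|u|^2$ are nonnegative.

Let $v$ be the weak limit in $L^2_\loc(\R^3)$ of a subsequence of $gu$. It vanishes for $z<0$, is divergence-free off the axis, and satisfies $\int_{B_R}|v|^2\le R^{1-\alpha}$. Consider the dipole
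\[
A=\frac{\rho\,e_\theta}{|x+e_3|^3},\qquad\curl A=\nabla\varphi,\qquad\varphi=-\frac{z+1}{|x+e_3|^3},
\]
and the cutoff $\psi=(1-\zeta(\rho/\delta))\,\zeta(|x|/K)$. By \eqref{divcurl}, along the subsequence,
\[
\limsup_n\int\psi|A|\,\gamma|u|^2\,dx\le\int v\cdot\curl(\psi A)=\int v\cdot(\nabla\psi\times A-\varphi\nabla\psi).
\]
On $\{z\ge0\}$ we have $|A|+|\varphi|\le C(1+|x|)^{-2}$. So the right side is at most
\[
C_K\|v\|_{L^2(B_{2K}\cap\{\rho\le2\delta\})}+CK^{-3}\int_{B_{2K}}|v| .
\]
This tends to zero when $\delta\to0$ and then $K\to\infty$. As the subsequence was arbitrary, $\gamma|u|^2\to0$ in $L^1_\loc(\Pi)$.

By Step 1, $\gamma$ is bounded in $L^1_\loc(\Pi)$. The Cauchy--Schwarz inequality gives $\gamma|u|\to0$ there. So $\nabla g\to0$ in $L^1_\loc(\Pi)$, by \eqref{gradg}.

Given $0<\delta<K$, Fubini's theorem provides, for large $n$, a rectangle $[\rho_1,\rho_2]\times[0,z_1]$ along whose boundary the integral of $|\nabla g|$ is less than one. Here $\rho_1\in(\delta/2,\delta)$ and $\rho_2,z_1\in(K,2K)$. Since $g=0$ on the bottom side, $g<1$ on the whole boundary, and so $\Phi<2\kappa$ there. The second equation in \eqref{Ber} and the maximum principle give $\Phi\le2\kappa$ inside. As $\Phi$ is even in $z$ and $\kappa$ is arbitrary, the claim follows.

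\subsection*{Step 4: $\mu$ is carried by the axis}
Fix $L>1$. Let $\chi_0$ be smooth on $[0,\infty)$, strictly decreasing on $[0,L]$ from $\chi_0(0)=1$, and zero beyond $L$. For $0<\delta<1<K$ put
\[
\chi=\chi_0(\rho)\bigl(1-\zeta(\rho/\delta)\bigr),\qquad\xi=\frac1\rho\int_0^\rho\chi(t)\,t\,dt,
\]
\[
s=(K^2+\rho^2)^{1/2},\qquad\vartheta=\frac Ks\,\zeta(z/s),\qquad X=\xi\vartheta\Bigl(e_\rho+\frac{\rho z}{s^2}\,e_z\Bigr).
\]
If $\varphi=K\int_0^{z/s}\zeta$, then $X=\xi(\partial_z\varphi\,e_\rho-\partial_\rho\varphi\,e_z)$. Since $(\rho\xi)'=\rho\chi$, this shows that
\[
\dv X=\chi\vartheta .
\]
The divergence is thus nonnegative, with compact support in $\Pi$.

The functions $\xi$, $\rho\xi$ and $(\rho\xi)'$ are bounded in terms of $L$ only. On the support of $\vartheta$ we have $s\ge c(K+|x|)$. Hence
\[
\bigl|u\otimes u:\nabla X-\vartheta\xi'u_\rho^2\bigr|\le\frac{C_LK|u|^2}{(K+|x|)^2}.
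\]
By \eqref{norm}, the integral of the right side is at most $CK^{-\alpha}$, with $C$ independent of $n$, $\delta$ and $K$. Also $|\Delta X|\le C_{\delta,K}(1+|x|)^{-4}$, so $\nu\int u\cdot\Delta X\to0$. For large $n$ the support of $X$ misses that of the force. Testing \eqref{NSnu} with $X$ therefore gives
\[
\Bigl|\int\vartheta\bigl(\xi'u_\rho^2+\chi P\bigr)\Bigr|\le CK^{-\alpha}+o(1).
\]
Substitute $P=\Phi-\frac12|u|^2$ and $\xi'=\chi-\xi/\rho$. With $c_\delta=\xi/\rho-\chi/2$, Step 3 yields
\[
\int\vartheta\Bigl(c_\delta u_\rho^2+\frac\chi2u_z^2\Bigr)\le\int\vartheta\chi\Phi+CK^{-\alpha}+o(1)\le CK^{-\alpha}+o(1).
\]

The function $c_\delta$ is bounded by one, vanishes for $\rho\le\delta$, and is nonnegative for $\rho\ge L$. For $\rho>0$ it converges, as $\delta\to0$, to
\[
c_0(\rho)=\rho^{-2}\int_0^\rho\bigl(\chi_0(t)-\chi_0(\rho)\bigr)t\,dt>0 .
\]
Let $n\to\infty$, and then $\delta\to0$ by dominated convergence. We get
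\[
\int_{0<\rho<L}\vartheta\Bigl(c_0\,d\mu_\rho+\frac{\chi_0}2\,d\mu_z\Bigr)\le CK^{-\alpha}.
\]
As $K\to\infty$, $\vartheta\to1$ pointwise. By Fatou's lemma, $\mu$ vanishes on $\{0<\rho<L\}$. Since $L$ is arbitrary, the claim follows. In particular $u_n\rightharpoonup0$ weakly in $L^2_\loc(\R^3)$.

\subsection*{Step 5: $\mu$ vanishes on the axis}
We first show that
\begin{equation}\label{aniso}
\mu_\rho\le\mu_z .
\end{equation}
Let $\psi\ge0$ be axisymmetric, smooth and compactly supported in $\{z>0\}$. Let $v_n$ be the decaying divergence-free field with curl $w=\psi\omega_ne_\theta$. The difference $v_n-\psi u_n$ has divergence $-\nabla\psi\cdot u_n$ and curl $-\nabla\psi\times u_n$. It is therefore the convolution of $\nabla\psi\otimes u_n$ with a kernel homogeneous of degree $-2$. Such an operator is compact from $L^2(\operatorname{supp}\psi)$ to $L^2(\R^3)$. Hence $v_n-\psi u_n\to0$ in $L^2$.

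Write $v=v_n$, and let $\xi$ now denote the Fourier variable. Since $\dv v=0$ and $w_3=0$, we have $|\hat v_1|^2+|\hat v_2|^2=\xi_3^2|\xi|^{-4}|\hat w|^2$ and $|\hat v|^2=|\xi|^{-2}|\hat w|^2$. The multiplier $|\xi|^{-2}-2\xi_3^2|\xi|^{-4}$ has kernel $x_3^2/(4\pi|x|^3)$. Thus
\[
\int(v_z^2-v_\rho^2)=\frac1{4\pi}\iint\frac{(x_3-y_3)^2}{|x-y|^3}\,w(x)\cdot w(y)\,dx\,dy .
\]
If $\theta\in[0,\pi]$ is the difference between the azimuths of $x$ and $y$, then $w(x)\cdot w(y)=|w(x)||w(y)|\cos\theta$. The kernel is nonincreasing in $\theta$, so the integral is nonnegative. In the limit, $\int\psi^2d\mu_\rho\le\int\psi^2d\mu_z$. By symmetry, and because $\mu(\{0\})=0$, this proves \eqref{aniso}.

Finally let
\[
Z(z)=\zeta(z/K)\arctan z,\qquad X=\curl\bigl(\rho Z(z)\zeta(\rho)e_\theta\bigr).
\]
For $\rho\le1$ we have $X=2Ze_z-\rho Z'e_\rho$. Since $zZ\ge0$, we have $f_n\cdot X\ge0$ for large $n$. Test \eqref{NSnu} with $X$ and let $n\to\infty$. By Step 4 only the values of $\nabla X$ on the axis matter, and we obtain
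\[
\int Z'\,(2\,d\mu_z-d\mu_\rho)\le0 .
\]
By \eqref{aniso}, $2\mu_z-\mu_\rho\ge\frac12\mu$. Therefore
\[
\frac12\int\frac{\zeta(z/K)}{1+z^2}\,d\mu\le\frac CK\,\mu(B_{3K})\le CK^{-\alpha}.
\]
Letting $K\to\infty$ gives $\mu=0$. This contradicts $\mu(\overline{B_1})\ge1$ and completes the proof of Proposition~\ref{morrey}.\qed

\end{document}
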